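\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\K{\mathbb{K}}
\def\G{\mathbb{G}}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\ve{\varepsilon}
\def\wt{\widetilde}
\def\ol{\overline}
\def\dist{\mathrm{dist}}
\def\Jac{\mathrm{Jac}\,}
\def\Leb{\mathrm{Leb}}
\title{\bf Birational Surface Dynamics and \\
the Dynamical Manin--Mumford Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We solve the dynamical Manin--Mumford problem for all birational maps of complex projective surfaces with first dynamical degree greater than one. An irreducible curve can carry infinitely many periodic points for only two reasons. Either an iterate of the map fixes it pointwise, or it lifts, on a generically finite cover of the surface, to a curve of fixed points of an involution that conjugates an iterate to its inverse. For plane polynomial automorphisms this is the conjecture of Dujardin and Favre recently proved by Gauthier and Zhang. The new cases include automorphisms of K3 surfaces, Cremona transformations, and the nonlinear monodromy of the sixth Painlev\'e equation.
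\end{abstract}

\section{Introduction} \label{sec:intro}

A birational map $f$ of a complex projective surface has many periodic points as soon as its first dynamical degree $\la(f)$ exceeds one. Iwasaki and Uehara \cite{IU2} counted them for a large class of area-preserving maps, and Xie \cite{X1} proved that they are always Zariski dense. The difficulty in \cite{IU2} comes from the curves that consist of periodic points. Such curves are now known to be finite in number \cite{Ca2}. However, a curve may contain infinitely many periodic points without consisting of them, and without being invariant. The {\sl dynamical Manin--Mumford problem} asks for a description of all curves with infinitely many periodic points.

The name comes from the following theorem of Raynaud \cite{Ra} and of Ihara, Serre and Tate \cite{La}. It settles the problem for hyperbolic group automorphisms, whose periodic points are the torsion points.

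\begin{theorem} \label{thm:MM}
Let $\G$ be a complex Abelian surface or $(\C^*)^2$. An irreducible curve in $\G$ with infinitely many torsion points is the translate of a connected algebraic subgroup by a torsion point.
\end{theorem}

Conservative dynamics offers another source of examples. Suppose that an involution $\si$ satisfies $\si f \si = f^{-1}$ and fixes a curve $C$ pointwise. An orbit that meets $C$ at times $0$ and $n$ is symmetric about both times, so it has period $2n$. Dujardin and Favre \cite{DuF} conjectured that there are no other examples among polynomial automorphisms of $\C^2$. They proved this when the Jacobian does not have modulus one, and Gauthier and Zhang \cite{GZ} have recently obtained the full statement.

\begin{theorem}[\cite{GZ}] \label{thm:GZ}
Let $f$ be a polynomial automorphism of $\C^2$ with $\la(f)>1$. An irreducible curve contains infinitely many periodic points if and only if it is the fixed locus of a polynomial involution conjugating an iterate of $f$ to its inverse.
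\end{theorem}

Polynomial automorphisms are very special birational maps. Their Green functions are continuous, and their dynamics near infinity is explicit. An automorphism of a K3 surface has no such region at infinity, and a general birational map need not have continuous Green functions. To our knowledge the problem has remained open for both classes, and also for the maps of cubic surfaces that motivated \cite{IU2}. In this article we solve it for every birational surface map with $\la(f)>1$.

\section{Main Results} \label{sec:main}

Let $f : X \to X$ be a birational map of a smooth complex projective surface, with indeterminacy set $I(f)$. Its first dynamical degree is the exponential growth rate of the norm of $(f^n)^*$ on $H^{1,1}(X)$. The map is {\sl algebraically stable} (AS) if $(f^n)^* = (f^*)^n$ on $H^{1,1}(X)$ for all $n \ge 1$. This can always be achieved by finitely many blow-ups \cite{DF}.

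\begin{definition} \label{def:periodic}
A point $x$ is {\sl periodic} if, for some $n \neq 0$, the map $f^n$ is holomorphic at $x$ and fixes $x$. For an irreducible curve $C$, let $C_n$ be its strict transform by $f^n$. We call $C$ {\sl invariant} if $C_n = C$ for some $n \ge 1$. As in \cite{IU2}, we call it a {\sl periodic curve} if some $f^n$ with $n \ge 1$ induces the identity on it. We call it {\sl wandering} if the $C_n$ $(n \in \Z)$ are pairwise distinct curves.
\end{definition}

\begin{definition} \label{def:mirror}
A wandering curve $C$ is a {\sl mirror} if there exist a smooth projective surface $Y$, a surjective morphism $\pi : Y \to X$, birational maps $\wt f$ and $\si$ of $Y$, an integer $n \ge 1$, and an irreducible curve $D \subset Y$ such that
\[
\pi \wt f = f^n \pi, \qquad \si^2 = \mathrm{id}, \qquad
\si \wt f \si = \wt f^{-1}, \qquad \si|_D = \mathrm{id}, \qquad \pi(D) = C.
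\]
\end{definition}

Our first theorem is the classification.

\begin{theorem} \label{thm:main}
Let $f$ be an AS birational map of a smooth complex projective surface with $\la(f) > 1$. An irreducible curve contains infinitely many periodic points of $f$ if and only if it is a periodic curve or a mirror.
\end{theorem}

\begin{remark} \label{rem:main}
No assumption is made on the field of definition or on the recurrence of the indeterminacy points. The cover $\pi$ is needed in general. For example, let $\phi$ be the golden ratio and let $f$ be multiplication by $\phi^2$ on $\C^* \otimes \Z[\phi] \cong (\C^*)^2$. The one-parameter subgroup $C$ in the direction $v = 3+\phi$ contains infinitely many periodic points. The graph of a reversor of $f^n$ fixing $C$ must contain the points $(f^{nk}x, f^{-nk}x)$ for $x \in C$ and $k \in \Z$. So this reversor is the correspondence induced by $u \mapsto (v/v')u'$, where the prime denotes Galois conjugation. It is multivalued because $v/v' \notin \Z[\phi]$.
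\end{remark}

The second theorem gives a situation in which no cover is needed.

\begin{theorem} \label{thm:main2}
Let $S$ be a smooth simply connected surface, either affine or projective. Let $f$ be an automorphism of $S$ with $\la(f)>1$ and without invariant curves in $S$. An irreducible curve $C \subset S$ contains infinitely many periodic points if and only if it is fixed pointwise by an involution $\si \in \mathrm{Aut}(S)$ such that $\si f^n \si = f^{-n}$ for some $n \ge 1$.
\end{theorem}

For $S = \C^2$ there are no invariant curves \cite{BS}, and involutions are linearizable, so we recover Theorem \ref{thm:GZ}. On a K3 surface an invariant curve is a $(-2)$-curve, by the Hodge index theorem. Hence Theorem \ref{thm:main2} applies to every automorphism of positive entropy of a projective K3 surface without $(-2)$-curves.

The third theorem connects mirrors with the area-preserving property.

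\begin{theorem} \label{thm:main3}
In the situation of Theorem $\ref{thm:main}$, suppose that $f^*\Omega = \delta\,\Omega$ for a nonzero rational $2$-form $\Omega$ and a constant $\delta$ that is not a root of unity. Then every irreducible curve other than a periodic curve contains only finitely many periodic points.
\end{theorem}

The proof of Theorem \ref{thm:main} revolves around the curves
\begin{equation} \label{eqn:Delta}
\Delta_n := \ol{\{\, (f^n x, f^{-n}x) \mid x \in C \,\}} \subset X \times X
\qquad (n \in \Z).
\end{equation}
If their union is not Zariski dense, a component of its closure provides $Y$, and $\si$ is the exchange of the factors. Suppose that the union is dense. We then use arithmetic equidistribution twice. On $C$ it shows that the two Green currents of $f$ have proportional slices. On $X \times X$ it shows that the past and the future of a random point of $C$ become independent. Together these facts force the slices of the Green currents along stable and unstable manifolds to be Lebesgue measures. A rigidity theorem then shows that $f$ comes from an algebraic group, and Theorem \ref{thm:MM} gives a contradiction.

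The first use of equidistribution, and the idea of combining it with Pesin theory along $C$, are due to Dujardin and Favre \cite{DuF}. Equidistribution on an auxiliary product goes back to the work of Ullmo and S.-W. Zhang on the Bogomolov conjecture; see \cite{GNY} for split maps. The rigidity theorem extends one of Cantat and Dupont \cite{CD}.

Section \ref{sec:pesin} collects the ergodic theory that we need, and Section \ref{sec:wandering} studies the iterates of a wandering curve. Section \ref{sec:height} contains the arithmetic. Sections \ref{sec:flat} and \ref{sec:rigid} treat flatness and rigidity. The three theorems are proved in Section \ref{sec:mirror} and applied to the Painlev\'e cubic surfaces in Section \ref{sec:example}.

\section{Green Currents and Pesin Boxes} \label{sec:pesin}

From now on $f$ is AS, $\la := \la(f) > 1$ and $g := f^{-1}$. We fix a projective embedding of $X$, with hyperplane class $L$ and Fubini--Study form $\om$. The letter $K$ denotes positive constants. Every statement about $f$ has a counterpart for $g$, which we use freely.

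The countable sets $O^+ := \bigcup_{n \ge 0} g^n I(f)$ and $O^- := \bigcup_{n \ge 0} f^n I(g)$ are disjoint. The forward orbit of $x$ is defined when $x \notin O^+$, and the backward orbit when $x \notin O^-$. We call $x$ {\sl regular} if both are defined and avoid $I(f) \cup I(g)$. All iterates are then local isomorphisms at $x$. A wandering curve has at most countably many non-regular points.

\begin{lemma} \label{lem:regular}
All but finitely many periodic points of $f$ are regular. A wandering curve of any birational map remains a wandering curve on every AS model of that map.
\end{lemma}

\begin{proof}
At least one half-orbit of a periodic point is defined, and it is a cycle. The point is regular unless this cycle meets $I(f) \cup I(g)$, and only finitely many cycles do so. For the second assertion, note that a birational conjugacy contracts only finitely many $C_n$. If it contracted one of them to a point $p$, then on the new model $p$ would lie in $I(f^k) \cap I(g^k)$ for large $k$. This is impossible on an AS model.
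\end{proof}

We recall some results of Diller and Favre \cite{DF} and of Bedford and Diller \cite[\S\S2, 4]{BD}. The number $\la$ is a simple eigenvalue of $f^*$ and of $f_* = g^*$ on $H^{1,1}(X)$, and the other eigenvalues have modulus at most one. The corresponding eigenvectors $\theta^+$ and $\theta^-$ are nef, and we scale them so that $\theta^+ \cdot \theta^- = 1$. They contain positive closed currents $T^\pm$ such that $f^*T^+ = \la T^+$, $f_*T^- = \la T^-$, and
\begin{equation} \label{eqn:green}
\la^{-n} f^{n*}\eta \to (\eta \cdot \theta^-)\, T^+, \qquad
\la^{-n} f^n_*\eta \to (\eta \cdot \theta^+)\, T^-
\end{equation}
for every smooth closed $(1,1)$-form $\eta$. One can choose the AS model so that either $X$ is rational or $f$ is an automorphism, and so that
\begin{equation} \label{eqn:normal}
\theta^+ \cdot f(p) > 0 \quad (p \in I(f)), \qquad
\theta^- \cdot g(q) > 0 \quad (q \in I(g)).
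\end{equation}
We work on such a model in Sections \ref{sec:pesin}--\ref{sec:rigid}.

Let $\pi_1, \pi_2$ be the projections of the minimal resolution of the graph of $f$. For a nef class $\eta$, the $\pi_1$-exceptional divisor
\begin{equation} \label{eqn:E}
E_\eta := \pi_1^* f^*\eta - \pi_2^*\eta
\end{equation}
is effective. By (\ref{eqn:normal}) and the negativity lemma, the support of $E_{\theta^+}$ is all of $\pi_1^{-1}I(f)$. Represent $H^{1,1}(X,\R)$ by a space of smooth forms containing $\om$, and let $\om^+$ represent $\theta^+$. For $\eta$ in this space, write $f^*\eta = \eta' + dd^c\gamma_\eta$ with $\eta'$ in the same space and $\gamma_\eta$ linear in $\eta$. Put $\ell := 1 + |\log \dist(\cdot, I(f))|$, or $\ell := 1$ if $I(f)$ is empty. Then $T^+ = \om^+ + dd^c G^+$, and
\begin{equation} \label{eqn:gamma}
G^+ = \sum_{j \ge 0} \la^{-j-1} \gamma_{\om^+} \circ f^j, \qquad
|\gamma_\eta| \le K \|\eta\| \, \ell, \qquad \gamma_{\om^+} \le K - \ell/K.
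\end{equation}

The ergodic theory of $f$ is developed in \cite{BD,Du} under the condition
\begin{equation} \label{eqn:BD}
\sum_{n \ge 0} \la^{-n} \ell(f^n q) < \infty \quad (q \in I(g)),
\qquad \mbox{and likewise with $f$ and $g$ exchanged}.
\end{equation}
We assume it in the rest of this section. In Section \ref{sec:height} we shall obtain it by changing the complex embedding of a field of definition.

\begin{definition} \label{def:box}
A {\sl box} consists of a coordinate bidisc $U$, compact families $\{D^s_a\}_{a \in A}$ and $\{D^u_b\}_{b \in B}$ of disjoint vertical and of disjoint horizontal graphs in $U$, and non-atomic measures $\nu^+$ on $A$ and $\nu^-$ on $B$ of full support, with the following properties.
\begin{enumerate}
\item $D^s_a$ and $D^u_b$ meet transversally at a single point $[a,b]$. The set of these points is denoted by $P$, which also serves as the name of the box.
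\item The {\sl leaves} $D^s_a$ are pieces of Pesin local stable manifolds. The maps $f^n$ $(n \ge 0)$ are local isomorphisms along them and contract them exponentially, uniformly in $a$. The same holds for $D^u_b$ and $g$.
\item The currents $T_P^+ := \int [D^s_a] \, d\nu^+$ and $T_P^- := \int [D^u_b] \, d\nu^-$ satisfy $T_P^\pm \le T^\pm$, and $(T^+ \wedge T^-)|_P = T_P^+ \wedge T_P^- = \nu^+ \otimes \nu^-$.
\end{enumerate}
\end{definition}

\begin{theorem}[\cite{BD,Du}; see \cite{Ca1,CD} for automorphisms] \label{thm:ergodic}
Under condition $(\ref{eqn:BD})$, the function $G^+$ is integrable for the trace measure of $T^-$, and $\mu := T^+ \wedge T^-$ is an invariant mixing probability measure. It charges no algebraic curve, it integrates $G^\pm$, and its Lyapunov exponents are finite, nonzero and of opposite signs. Pesin theory applies to $\mu$, and countably many boxes cover a set of full measure.
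\end{theorem}

The last assertion is the local product structure of \cite[Theorems 1 and 2]{Du}, which follows the model of \cite{BLS}. Wedge products of closed currents dominated by $T^+$ and $T^-$ are defined, and are monotone in both factors \cite[\S4.1]{Du}.

We may and do assume that {\sl the currents $T_P^\pm$ have continuous potentials}. Indeed, write $D^s_a = \{z = \varphi_a(w)\}$. The potential $\int \log|z - \varphi_a(w)| \, d\nu^+(a)$ is locally bounded below by $G^+ - K$, so it is finite $\mu$-almost everywhere on $P$. By Harnack's inequality, the quantities $\log(2/|\varphi_a(w) - \varphi_{a'}(w)|)$ for different $w$ are locally uniformly comparable. Egorov's theorem therefore gives a compact subset of $A$, of almost full measure, on which the logarithmic kernel is uniformly integrable. The restricted potential is continuous.

We shall call the points of a suitable invariant set of full measure {\sl typical}. This set consists of regular points, and we shrink it whenever needed. For typical $x$, the direct limit of the local unstable manifolds of the points $g^n x$ is isomorphic to $\C$. This gives a holomorphic map $\psi^u_x : \C \to X$, measurable in $x$, with
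\[
\psi^u_x(0) = x, \qquad (\psi^u_x)'(0) \neq 0, \qquad
f^n \psi^u_x(\zeta) = \psi^u_{f^n x}(\alpha_n(x)\zeta).
\]
Here $|\alpha_n(x)|$ tends exponentially to $\infty$ as $n \to +\infty$ and to $0$ as $n \to -\infty$. The parametrizations attached to two typical points of one unstable manifold differ by an affine map. We define $\psi^s_x$ in the same way. Two consequences of the stable manifold theorem will be used.
\begin{enumerate}
\item[(a)] Suppose that two stable manifolds, either typical or leaves of boxes, meet at a point where all $f^n$ $(n \ge 0)$ are local isomorphisms. Then they have the same germ there. The same holds for unstable manifolds and $g$.
\item[(b)] For typical $x$, the map $\psi^u_x$ avoids $O^+$ and $\psi^s_x$ avoids $O^-$. Indeed, a point of $O^+$ has a backward orbit, so it lies on at most one unstable manifold, and that manifold is $\mu$-null. In particular, a typical stable manifold meets a typical unstable manifold only at regular points.
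\end{enumerate}
The {\sl leafwise measures} are the following Radon measures on $\C$:
\[
m^u_x := (\psi^u_x)^* T^+, \qquad m^s_x := (\psi^s_x)^* T^-.
\]
They are defined because $G^\pm(x)$ is finite. Invariance of $T^+$ gives
\begin{equation} \label{eqn:equiv}
m^u_{f^n x} = \la^n \, \alpha_n(x)_* m^u_x,
\end{equation}
where $t_*$ denotes push-forward by $\zeta \mapsto t\zeta$.

\begin{lemma} \label{lem:leafwise}
The typical points can be chosen so that, for each of them:
\begin{enumerate}
\item if $x = [a,b] \in P$, the slice $T^+|_{D^u_b}$ coincides with $\nu^+$ on $P \cap D^u_b$;
\item the point $\psi^u_x(\zeta)$ is typical for $m^u_x$-almost every $\zeta$;
\item $m^u_x$ has no atoms, and its support contains $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\mu|_P = T_P^+ \wedge T_P^- \le T^+ \wedge T_P^- = \int T^+|_{D^u_b} \, d\nu^-(b) \le \mu.
\]
This proves (1). It also shows that a $\mu$-null set is null for almost every slice $T^+|_{D^u_b}$. By recurrence, any bounded part of a typical unstable manifold is a forward image of a part of such a leaf. So an invariant null set is $m^u_x$-null for almost every $x$. Discarding the exceptional $x$, and repeating this countably many times, we obtain (2). Assertion (3) follows from (1) and (2).
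\end{proof}

We also need the conformality of stable holonomy. It is familiar for H\'enon maps, and we include the argument.

\begin{lemma} \label{lem:holonomy}
Let $x = [a,b] \in P$ be typical, and let $\delta$ be a holomorphic disc meeting $D^s_a$ transversally at $\delta(0)$. For small $\zeta$ with $\psi^u_x(\zeta) \in P$, let $\delta(h(\zeta))$ be the point of $\delta$ near $\delta(0)$ on the same stable leaf. Then $h(\zeta)/\zeta$ has a finite nonzero limit as $\zeta \to 0$.
\end{lemma}

\begin{proof}
Put $\delta_1 := \psi^u_x$ and $\delta_2 := \delta$. Take $\ve>0$ so small that the stable leaves contract faster than $e^{-5\ve n}$. Use Lyapunov charts along the orbit of $x$ whose sizes and distortions vary much more slowly than $e^{\pm\ve n}$. By the graph transform, for $n \ge n_0$ there are univalent maps $s_{i,n}$ on $\{|z| < e^{-\ve n}\}$, fixing $0$, such that $f^n \delta_i s_{i,n}$ is a graph parametrized by the horizontal displacement $z$ from $f^n\delta_i(0)$. The base points and tangent lines of the two graphs approach each other exponentially fast. Hence, for $q_n := s_{2,n}'(0)/s_{1,n}'(0)$, the numbers $q_{n+1}/q_n - 1$ are exponentially small. So $q_n$ has a finite nonzero limit.

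Take a small $\zeta_1 \neq 0$ and put $\zeta_2 := h(\zeta_1)$. Let $z_{i,n}$ be the displacement of $f^n\delta_i(\zeta_i)$. While these points are in the charts, $|z_{1,n} - z_{2,n}| \le K e^{-4\ve n}$. Stop at the first $n \ge n_0$ with $|z_{1,n}| \ge e^{-2\ve n}$. Up to this time both points stay on their graphs, so $\zeta_i = s_{i,n}(z_{i,n})$ and $|z_{i,n}| \le Ke^{-2\ve n}$. As $\zeta_1 \to 0$ we have $n \to \infty$, and Koebe's distortion theorem gives $\zeta_2/\zeta_1 = q_n(1+o(1))$.
\end{proof}

\section{Wandering Curves} \label{sec:wandering}

In this section we show that the slice of $T^+$ by a wandering curve is carried by transverse intersections with stable leaves. We start with a recursive inequality of the kind used by Xie \cite{X2}.

\begin{lemma} \label{lem:big}
For all large $k$, the class $f^{k*}L + g^{k*}L - 3L$ is big on a blow-up of $X$ that resolves $f^{\pm k}$. Hence there is a curve $\Sigma_k \subset X$ such that every irreducible curve $D \not\subset \Sigma_k$ satisfies
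\[
\deg f^k(D) + \deg g^k(D) \ge 3 \deg D.
\]
\end{lemma}

\begin{proof}
The class $N := f^{k*}L + g^{k*}L$ is nef on the blow-up, with $N^2 \asymp \la^{2k}$ and $N \cdot L \asymp \la^k$. By Siu's criterion, $N - 3L$ is big once $N^2 > 6\, N \cdot L$. Choose an effective divisor linearly equivalent to a multiple of $N-3L$. Let $\Sigma_k$ contain its image, the sets $I(f^{\pm k})$, and the curves contracted by $f^{\pm k}$.
\end{proof}

Let $C$ be a wandering curve with normalization $\iota : \wt C \to X$. Then $\iota_n := f^n \circ \iota$ is the normalization of $C_n$. The next result does not use (\ref{eqn:BD}). It is a variant of the convergence theorems of Favre and Guedj \cite{FG}.

\begin{proposition} \label{prop:converge}
There is a constant $c^+ > 0$ such that $\la^{-n}[C_n] \to c^+ T^-$ as $n \to +\infty$.
\end{proposition}

\begin{proof}
Let $M$ be the largest multiplicity of a point of $C$. At a point of $O^+$ the map $g^n$ is holomorphic, and $\iota = g^n \iota_n$. So $C_n$ has multiplicity at most $M$ at every point of $O^+$, for all $n \ge 0$. In particular $f_*[C_n] = [C_{n+1}] + R_n$, where the effective divisors $R_n$ have bounded degree. Thus
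\begin{equation} \label{eqn:total}
f^n_*[C_k] = [C_{n+k}] + \sum_{j<n} f_*^{n-1-j}R_{k+j} \qquad (k \ge 0),
\end{equation}
and the last sum has mass $O(\la^n)$ uniformly in $k$. Taking $k=0$ and using the spectrum of $f_*$, we see that the class of $C_n$ is $c^+\la^n\theta^-$ plus a term of polynomial growth, for some $c^+ \ge 0$. On the other hand, for a fixed large $k$ and all large $j$, the positive integers $e_j := \deg C_{jk}$ satisfy $e_{j+1} \ge 3e_j - e_{j-1}$ by Lemma \ref{lem:big}. They cannot decrease forever, and once $e_j \ge e_{j-1}$ they at least double at each step. Hence $c^+>0$.

Fix a smooth probability volume form and put $J_n := \log|\Jac g^n|^2$. We claim that
\begin{equation} \label{eqn:J}
\|J_n\|_{L^1} = O(\la^n).
\end{equation}
For a difference $u$ of quasi-plurisubharmonic functions, let $\|u\|_*$ be the least mass of positive closed currents $R^\pm$ with $dd^cu = R^+ - R^-$. Then $\|u - \int u\|_{L^q} \le K_q\|u\|_*$ for all $q<\infty$. Since $|\Jac f|^2$ is a probability density in $L^{1+\ve}$ for some $\ve > 0$, we also have $|\int u \circ g - \int u| \le K\|u\|_*$. Finally, $\|u \circ g^j\|_* \le K\la^j\|u\|_*$. These three estimates give $\|u \circ g^j\|_{L^1} = O(\la^j)$. Now (\ref{eqn:J}) follows from $J_n = \sum_{j<n} J_1 \circ g^j$.

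Fix $k, l \ge 1$ and write $[C_k] = \beta + dd^c u$ with $\beta$ smooth and $u \le 0$. The function $e^{|u|/M_k}$ is integrable on $X$ for some $M_k$. Since $I(f^l) \subset O^+$, Skoda's theorem shows that $e^{|u|/M}$ is integrable on a neighborhood $W$ of $I(f^l)$. The inequality $t \le e^t$ and a change of variables give
\[
\int_{\{g^n \in W\}} \Bigl( \frac{|u| \circ g^n}{M} + J_n \Bigr) \le \int_W e^{|u|/M}.
\]
The same holds for $X \setminus W$ with $M_k$ in place of $M$. As $\Jac f^l$ is bounded outside $W$, we have $-J_n \le -J_{n-l} + O(1)$ on $\{g^n \notin W\}$. Therefore
\[
\limsup_{n \to \infty} \la^{-n}\|u \circ g^n\|_{L^1} \le K(M + M_k\la^{-l}),
\]
with $K$ independent of $k$ and $l$. Let $l \to \infty$, and use (\ref{eqn:green}) and (\ref{eqn:total}). For any cluster value $S$ of $\la^{-n}[C_n]$, the currents $\la^kS - (C_k \cdot \theta^+)T^-$ are then weakly bounded as $k$ varies. Dividing by $\la^k$ and letting $k \to \infty$, we get $S = c^+T^-$.
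\end{proof}

Now assume (\ref{eqn:BD}). For a box $P$ and $k \ge 0$, define measures on $\wt C$ by
\[
\tau^\pm_{k,P} := \la^{-k} \iota_{\pm k}^* T_P^\pm.
\]
Only countably many leaves are tangent to $C_k$ \cite[Lemma 6.4]{BLS} or pass through its singular points. So $\tau^+_{k,P}$ is non-atomic and is carried by transverse intersections. Near each of them it is the image of $\la^{-k}\nu^+$ under holonomy.

\begin{proposition} \label{prop:slice}
Assume $(\ref{eqn:BD})$, and assume that $C$ contains a regular periodic point. Then $\iota_n^*\om/\deg C_n$ converges, as $n \to +\infty$, to a probability measure $\mu_C^+$ on $\wt C$. A set is $\mu_C^+$-null if and only if it is null for every $\tau^+_{k,P}$. Moreover $(\iota_n)_*\mu_C^+ \to \mu$.
\end{proposition}

\begin{proof}
The function $G^+$ is finite at a regular periodic point, so the measures $\tau_k := \la^{-k}\iota_k^*T^+$ are defined. Any two of them agree outside a finite set, and their masses $\la^{-k}C_k \cdot \theta^+$ tend to $c^+$. Let $\tau$ be their common non-atomic part. It dominates each $\tau^+_{k,P}$.

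Choose finitely many disjoint compact subsets $Q_i$ of boxes $P_i$ with $\sum \mu(Q_i) > 1-\ve$, and disjoint neighborhoods $U_i$ of them inside the respective bidiscs. By Proposition \ref{prop:converge} and continuity of the potentials,
\begin{equation} \label{eqn:cross}
\la^{-k}[C_k] \wedge T^+_{P_i} \to c^+ \, T^- \wedge T^+_{P_i} \ge c^+ \mu|_{P_i}.
\end{equation}
Hence, for large $k$, the restrictions of $\tau^+_{k,P_i}$ to the disjoint sets $\iota_k^{-1}(U_i)$ have total mass at least $c^+(1-\ve)$. It follows that $\tau$ has mass $c^+$, that $\tau_k \to \tau$ in total variation, and that $\mu_C^+ := \tau/c^+$ has the stated null sets.

Put $c := \om \cdot \theta^-$ and write $\la^{-n}f^{n*}\om = \om_n + dd^cu_n$, where
\[
\om_n \to c\,\om^+, \qquad u_n = \sum_{j<n} \la^{-j-1}\gamma_{\om_{n-1-j}} \circ f^j.
\]
By (\ref{eqn:gamma}) we have $\sum_j \la^{-j}\ell \circ f^j \le K(1+|G^+|)$. Dominated convergence gives $u_n \circ \iota_k \to c\,G^+ \circ \iota_k$ in $L^1(\wt C)$. Moreover $\la^{-n}\iota_{n+k}^*\om \le \iota_k^*(\om_n + dd^cu_n)$, the difference being atomic. So every cluster value of $\la^{-n}\iota_n^*\om$ is dominated by $c\,\tau_k$ for all $k$. It has mass $c\,c^+$, so it equals $c\,\tau$.

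Finally, $\mu_C^+$ is a countable sum of measures, each of which is sent by some $\iota_k$ to a holonomy image of a measure $\phi\,\nu^+$ on a box. The forward iterates of such a measure have the same limits as those of $\phi\,\nu^+ \otimes \nu^-/\nu^-(B)$. The latter is absolutely continuous with respect to $\mu$, so mixing gives the last assertion.
\end{proof}

Replacing $f$ by $g$, we obtain a second probability measure $\mu_C^-$ on $\wt C$.

\section{Heights and Equidistribution} \label{sec:height}

Let $\K \ni \sqrt{-1}$ be a finitely generated field over which $X$, $f$, $C$, the indeterminacy points, and the finitely many auxiliary divisors used below are defined. Let $e$ be its transcendence degree. We use Moriwaki's heights \cite{Mo}; see also \cite[Chapter 5]{YZ}.

Let $\mathcal B$ be the normalization of $\P^e_\Z$ in $\K$. Let $\ol H$ be the pull-back of $\mathcal O(1)$ with the metric $|s|/\max|x_i|$. This hermitian line bundle is nef, and $\ol H^{e+1} = 0$. Let $dt$ be the probability measure on $\mathcal B(\C)$ proportional to $c_1(\ol H)^e$. It comes from Haar measure on the unit torus, so almost every $t$ defines an embedding $\K \to \C$. A subscript $t$ denotes the corresponding complex object. Complex conjugation exchanges two disjoint halves of $\mathcal B(\C)$, so conjugation invariance of metrics puts no restriction on our test functions.

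Let $Y$ be a projective variety of dimension $r$ over $\K$, with a projective model $\mathcal Y \to \mathcal B$. For hermitian $\Q$-line bundles on $\mathcal Y$, let $\langle \ol A_0 \cdots \ol A_r \rangle$ be the arithmetic intersection number $\ol A_0 \cdots \ol A_r \cdot \ol H^e$, divided by the mass of $c_1(\ol H)^e$. The height $h_{\ol A}(y)$ of $y \in Y(\ol\K)$ is the analogous number on the closure of $y$, divided by $[\K(y):\K]$. Let $\delta_y$ be the $dt$-average of the uniform probability measures on the conjugates of $y$ in $Y_t$. The trivial bundle $\ol{\mathcal O}(\phi)$ with norm $e^{-\phi}$ has height $\int \phi \, d\delta_y$.

Up to bounded functions, heights depend only on the divisor class on $Y$, and they are additive and functorial. If $E$ is an effective divisor with Green function $u \ge 0$ on a model, then
\begin{equation} \label{eqn:effective}
h_E(y) \ge \int u \, d\delta_y - O(1) \qquad (y \notin E).
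\end{equation}
We do not need the Northcott property.

Yuan's theorem \cite{Yu} says the following. If $\ol A$ and $\ol B$ are nef on an arithmetic variety of dimension $d$ and $\ol A^d > d \, \ol A^{d-1} \ol B$, then a positive multiple of $\ol A - \ol B$ has a nonzero section of norm at most one. Apply it to $\ol A + N\ol H$ and $\ol B$ on $\mathcal Y$. All products containing $\ol H^{e+1}$ vanish. So the difference of the two sides is a polynomial in $N$ of degree at most $e$, in which the coefficient of $N^e$ is a positive multiple of $\langle \ol A^{r+1} \rangle - (r+1)\langle \ol A^r \ol B \rangle$. Since $h_{\ol H} = 0$, taking $N$ large gives
\begin{equation} \label{eqn:yuan}
\langle \ol A^{r+1} \rangle > (r+1)\langle \ol A^r \ol B \rangle
\ \Longrightarrow \ h_{\ol A} \ge h_{\ol B} \mbox{ on a dense Zariski open set.}
\end{equation}

The following lemma is due to Jonsson and Reschke \cite{JR} over number fields. Li \cite{Li} has proved a version for finitely generated fields. We give the proof for our measure $dt$.

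\begin{lemma} \label{lem:energy}
For almost every $t$, the map $f_t$ satisfies $(\ref{eqn:BD})$.
\end{lemma}

\begin{proof}
We may assume that $X$ is rational. Choose heights $h_\eta$ depending linearly on $\eta \in \mathrm{Pic}(X) \otimes \R$. By (\ref{eqn:E}),
\[
h_\eta(fx) = h_{f^*\eta}(x) - h_{E_\eta}(x) + O(\|\eta\|) \qquad (x \notin I(f)).
\]
For nef $\eta$ this gives $h_\eta(fx) \le h_{f^*\eta}(x) + O(\|\eta\|)$, and $f^*\eta$ is again nef. Let $q \in I(g)$. Iteration yields $h_L(f^nq) = O(\la^n)$, hence $h_{\theta^+}(f^nq) = O(\la^n)$. Taking $\eta = \theta^+$ and telescoping, we find $\sum \la^{-n}h_{E_{\theta^+}}(f^nq) < \infty$. On each fiber, a Green function of $E_{\theta^+}$ is bounded below by $\ell/K_t - K_t$. The lemma follows from (\ref{eqn:effective}) and Fubini's theorem.
\end{proof}

\begin{lemma} \label{lem:bounded}
If $C$ is wandering, then $h_L$ is bounded on the union of the orbits of the regular periodic points of $C$.
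\end{lemma}

\begin{proof}
These points are algebraic over $\K$, because each iterate has only finitely many fixed points on $C$. Fix $k$ as in Lemma \ref{lem:big}. Outside $\Sigma_k$ we have
\[
h_L(f^kx) + h_L(g^kx) \ge 3h_L(x) - O(1).
\]
Let $x$ have maximal height in one of the orbits. If $x \notin \Sigma_k$, this inequality bounds $h_L(x)$. Otherwise $x$ lies on a component $D$ of $\Sigma_k$, which is invariant or wandering since $x$ is regular. If $D$ is invariant, the orbit lies in the finite union of the iterates of $D$. This union meets $C$ in a finite set, so only finitely many orbits are concerned. If $D$ is wandering, Proposition \ref{prop:converge} gives $n$ with $\deg f^n(D) > 2\deg D$. Then $h_L \circ f^n \ge 2h_L - O(1)$ on $D$, which again bounds $h_L(x)$.
\end{proof}

A sequence is {\sl generic} if every proper subvariety over $\K$ contains only finitely many of its terms. We need equidistribution for varying line bundles. The argument follows Yuan \cite{Yu}, Gauthier \cite{Ga} and Yuan--Zhang \cite{YZ}.

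\begin{lemma} \label{lem:equi}
Let $(y_j)$ be a generic sequence of bounded height in $Y(\ol\K)$. Let $\ol M_k$ be nef hermitian $\Q$-line bundles on birational modifications of $\mathcal Y$. Assume that $\inf M_k^r > 0$, that $(M_k + A)^r$ is bounded for an ample $A$ on $Y$, and that $\limsup_j h_{\ol M_k}(y_j) \to 0$ as $k \to \infty$. Then the measures $\delta_{y_j}$ and the measures $(M_k^r)^{-1}\int c_1(\ol M_{k,t})^r \, dt$ converge to the same limit on $\mathcal Y(\C)$.
\end{lemma}

\begin{proof}
Take a smooth function $\phi \ge 1$ and write $\ol{\mathcal O}(\phi) = \ol A_1 - \ol A_2$ with $\ol A_i$ nef. Let $I_k$ be the integral of $\phi$ for the $k$-th curvature measure. Applying (\ref{eqn:yuan}) with constant metrics $\ol B = \ol{\mathcal O}(c)$, we get, for every nef $\ol N$,
\[
\langle \ol N^{r+1} \rangle \le (r+1) \, N^r \, \liminf_j h_{\ol N}(y_j).
\]
With $\ol N = \ol M_k + \ol A_1 + \ol A_2$, this shows that the mixed intersection numbers of $\ol M_k$, $\ol A_1$, $\ol A_2$, which are nonnegative, are bounded as $k \to \infty$.

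Now take $\ol A = \ol M_k + \ve\ol A_1$ and $\ol B = \ve(\ol A_2 + \ol{\mathcal O}(c))$, with $\ve>0$ small and rational and $0 \le c \le \max\phi$. Expanding, we find
\[
\langle \ol A^{r+1} \rangle - (r+1)\langle \ol A^r \ol B \rangle
\ge (r+1)\,\ve\,\bigl( M_k^r\,(I_k - c) - K\ve \bigr).
\]
This is positive for $c = I_k - K'\ve$, with $K'$ independent of $k$ and $\ve$. By (\ref{eqn:yuan}), for large $j$,
\[
\int \phi \, d\delta_{y_j} \ge I_k - K'\ve - \ve^{-1}h_{\ol M_k}(y_j).
\]
Let $j \to \infty$, then $k \to \infty$, then $\ve \to 0$. We obtain $\liminf_j \int \phi \, d\delta_{y_j} \ge \limsup_k I_k$. Applying this also to a constant minus $\phi$ proves the lemma.
\end{proof}

\begin{proposition} \label{prop:independent}
Let $C$ be a wandering curve with infinitely many periodic points, and suppose that $\bigcup_n \Delta_n$ is Zariski dense in $X \times X$. Then there is a complex embedding of $\K$ for which:
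\begin{enumerate}
\item condition $(\ref{eqn:BD})$ holds;
\item $\mu_C^+ = \mu_C^- =: \mu_C$;
\item if $\nu_n := (\iota_n, \iota_{-n})_*\mu_C$, then $\mu \times \mu$ is the limit, as $i \to \infty$, of finite convex combinations $\sum_{n \ge i} p_{i,n}\nu_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (1) holds for almost every $t$ by Lemma \ref{lem:energy}. Let $c_1, c_2, \dots$ be distinct points of $\wt C$ lying over regular periodic points. Give $L$ the Fubini--Study metric. By Proposition \ref{prop:converge} and Lemma \ref{lem:bounded}, Lemma \ref{lem:equi} applies to $(c_j)$ and $\lceil\la^k\rceil^{-1}\iota_{\pm k}^*\ol L$, for either sign. By Proposition \ref{prop:slice},
\[
\lim_j \delta_{c_j} = \int \mu^+_{C,t} \, dt = \int \mu^-_{C,t} \, dt.
\]
So (2) holds for almost every $t$.

The exchange of the factors sends $\Delta_n$ to $\Delta_{-n}$, so $\bigcup_{n \ge j}\Delta_n$ is dense for every $j$. Enumerate the proper subvarieties of $X \times X$ over $\K$. Choose $n_j \ge j$ such that $\Delta_{n_j}$ lies in none of the first $j$ of them. Then choose $i$ so large that $y_j := (\iota_{n_j}(c_i), \iota_{-n_j}(c_i))$ avoids these subvarieties, and that $\delta_{y_j}$ is within $1/j$ of $\int \nu_{n_j,t} \, dt$ in a metric for the weak topology.

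Put $\ol N_k := \lceil\la^k\rceil^{-1}(f^{k*}\ol L + g^{k*}\ol L)$, and let $\mu_{k,t}$ be its normalized curvature measure on $X_t$. We have $N_k^2 \asymp 1$ and $N_k \cdot L \asymp 1$. By Lemma \ref{lem:bounded}, Lemma \ref{lem:equi} applies to $(y_j)$ and $\mathrm{pr}_1^*\ol N_k + \mathrm{pr}_2^*\ol N_l$, where $k$ and $l$ tend to infinity independently. For continuous functions $\phi, \phi'$ on the ambient projective space and $\chi$ on $\mathcal B(\C)$, it gives
\begin{equation} \label{eqn:double}
\lim_j \int \chi(t) \, \nu_{n_j,t}(\phi \otimes \phi') \, dt
= \lim_{k,l} \int \chi(t) \, \mu_{k,t}(\phi) \, \mu_{l,t}(\phi') \, dt.
\end{equation}
Take $\phi' = 1$. The first marginal of $\nu_{n,t}$ tends to $\mu_t$ by Proposition \ref{prop:slice}. Hence $\mu_{k,t}(\phi) \to \mu_t(\phi)$ weakly in $L^2(dt)$. Now let first $l$ and then $k$ tend to infinity in (\ref{eqn:double}). We find that $\nu_{n_j,t}(\phi \otimes \phi') \to \mu_t(\phi)\mu_t(\phi')$ weakly in $L^2(dt)$. Apply Mazur's lemma in a weighted Hilbert sum indexed by a countable dense family of pairs $(\phi,\phi')$. It gives convex combinations of the tails that converge strongly. A subsequence converges for almost every $t$, which proves (3).
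\end{proof}

\section{Flatness of Leafwise Measures} \label{sec:flat}

Let $\mathcal M$ be the space of nonzero non-atomic Radon measures on $\C$, with the vague topology. Write $m \sim m'$ if $m' = t_*m$ for some $t \in \C^*$. We have
\begin{equation} \label{eqn:closed}
m_n \to m \ \mbox{ and } \ (t_n)_*m_n \to m' \ \mbox{ in } \mathcal M
\quad \Longrightarrow \quad m \sim m'.
\end{equation}
Indeed, if a subsequence of $t_n$ tended to $0$ or to $\infty$, then $m'$ or $m$ would have an atom at the origin.

\begin{definition} \label{def:flat}
A map $f$ satisfying (\ref{eqn:BD}) is {\sl flat} if there is $V \in \{\R, \C\}$ such that $m^u_x \sim m^s_x \sim \Leb_V$ for almost every $x$. Here $\Leb_V$ is Lebesgue measure on $V \subset \C$.
\end{definition}

\begin{theorem} \label{thm:flat}
If the three conclusions of Proposition $\ref{prop:independent}$ hold, then $f$ is flat.
\end{theorem}

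The main step is the following comparison of the two families of measures.

\begin{lemma} \label{lem:compare}
Under the same assumptions, there is $\kappa > 0$ such that $m^u_x \sim \kappa \, m^s_y$ for $(\mu \times \mu)$-almost every $(x,y)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:slice} there are boxes $P$, $P'$ and integers $k$, $l$ such that the densities
\[
\rho^+ := d\tau^+_{k,P}/d\mu_C, \qquad \rho^- := d\tau^-_{l,P'}/d\mu_C
\]
are both positive on a set of positive measure. Let $\kappa \in (0,\infty)$ be an essential value of $\rho^+/\rho^-$ on this set, and fix $0<\ve<\kappa$. Choose a subset $E$ of positive measure on which $\rho^\pm$ are bounded away from zero and $|\rho^+/\rho^- - \kappa| \le \ve$. For $c \in E$, define $a(c)$ and $b'(c)$ by $\iota_k(c) \in D^s_{a(c)}$ and $\iota_{-l}(c) \in D^u_{b'(c)}$. We may assume that these intersections are transverse, and that $a(\cdot)$ and $b'(\cdot)$ are injective.

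Pick $c \in E$, $b \in B$ and $a' \in A'$ independently, according to the normalizations of $\mu_C|_E$ and of the transverse measures. Put
\[
x := g^k[a(c),b], \qquad y := f^l[a',b'(c)].
\]
The laws of $x$ and $y$ are bounded by a multiple of $\mu$. As $n \to +\infty$, the distance between $(f^nx, g^ny)$ and $(\iota_n(c), \iota_{-n}(c))$ tends to zero.

Use a coordinate on $\wt C$ centered at $c$. Consider the small $\zeta$ for which $f^k\psi^u_x(\zeta) \in P$. By Lemma \ref{lem:leafwise}, the holonomy $h$ sends the restriction of $m^u_x$ to this set onto $\rho^+\mu_C$ near $c$. By Lemma \ref{lem:holonomy}, $h$ has a nonzero complex derivative $h'(0)$. By the Besicovitch differentiation theorem, almost surely this set has $m^u_x$-density one at $0$, and $c$ is a Lebesgue point of $\rho^\pm$. Together with (\ref{eqn:equiv}), these facts show that along any subsequence
\[
m^u_{f^nx} \to m \quad \Longrightarrow \quad
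\la^n \bigl( \alpha_n(x)/h'(0) \bigr)_* \mu_C \to m/\rho^+(c).
\]
In the same way, if $m^s_{g^ny} \to m'$, then suitable linear images of $\la^n\mu_C$ tend to $m'/\rho^-(c)$. If both limits exist in $\mathcal M$, then (\ref{eqn:closed}) gives
\begin{equation} \label{eqn:match}
m \sim \bigl( \rho^+(c)/\rho^-(c) \bigr) \, m'.
\end{equation}

Let $R_\ve$ be the set of typical pairs $(x',y')$ such that $m^u_{x'} \sim \kappa' m^s_{y'}$ for some $\kappa'$ with $|\kappa'-\kappa| \le \ve$. Choose a compact set $Q$ of typical points on which $m^u$ and $m^s$ are continuous. Take it so large that the event $\Omega_n := \{f^nx \in Q, \, g^ny \in Q\}$ has probability at least $1/2$ for all $n$. By (\ref{eqn:closed}), the set $R_\ve \cap Q^2$ is compact. By (\ref{eqn:match}), it almost surely contains every cluster point of $(f^nx, g^ny)$ along the times at which $\Omega_n$ occurs.

Let $\nu_n'$ be the image under $(f^nx, g^ny)$ of our probability measure restricted to $\Omega_n$. Let $\nu'$ be a cluster value of $\sum_n p_{i,n}\nu_n'$. It has mass at least $1/2$, and by dominated convergence it is carried by $R_\ve \cap Q^2$. By Proposition \ref{prop:independent}(3), it is bounded by $(\mu \times \mu)/\mu_C(E)$. So $R_\ve$ has positive measure for $\mu \times \mu$. By (\ref{eqn:equiv}) it is invariant under $f \times g$, which is ergodic since $f$ is mixing. Hence it has full measure. Let $\ve \to 0$ and use (\ref{eqn:closed}) once more.
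\end{proof}

The remaining step is an invariance argument in the style of Katok and Spatzier \cite{KS}.

\begin{proof}[Proof of Theorem $\ref{thm:flat}$]
By Lemma \ref{lem:compare} and Fubini's theorem, there is $m \in \mathcal M$ with $m^u_x \sim m \sim \kappa\, m^s_x$ for all typical $x$. By (\ref{eqn:equiv}) we have $m = \la\,\alpha_*m$ for some $\alpha \in \C^*$, and necessarily $|\alpha|>1$. Let $\Gamma$ be the group of complex affine maps preserving $m$, and let $V \subset \C$ be its subgroup of translations. Multiplication by $\alpha$ normalizes $\Gamma$. So $V$ is a closed subgroup with $\alpha V = V$, which makes it a real vector subspace.

For $\gamma \in \Gamma$, the commutator $\alpha\gamma\alpha^{-1}\gamma^{-1}$ is the translation by $(\alpha-1)\gamma(0)$. Hence $\gamma(0) \in V$. By Lemma \ref{lem:leafwise}(2), the measure $m$ recentered at $m$-almost any point $\zeta$ is again equivalent to $m$ under $\sim$. This means that $\zeta = \gamma(0)$ for some $\gamma \in \Gamma$. Thus $m$ is carried by $V$ and invariant under $V$. As $m$ has no atoms, $V \neq \{0\}$. So $m$, and every positive multiple of it, is equivalent to $\Leb_\R$ or to $\Leb_\C$, according to the dimension of $V$.
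\end{proof}

\section{Rigidity of Flat Maps} \label{sec:rigid}

This section is devoted to the following theorem. For automorphisms and $V = \C$ it is due to Cantat and Dupont \cite{CD}. We follow them in showing that holonomies are isometries, an idea they attribute to Ghys. The new points are the case $V = \R$, the possible discontinuity of $G^\pm$, and the fact that stable manifolds may cross at points of $O^+$.

\begin{theorem} \label{thm:rigid}
If $f$ is flat, then there exist a group $\G$, equal to an Abelian surface or to $(\C^*)^2$, a dominant rational map $\Phi : \G \to X$, an integer $n \ge 1$, and a group automorphism $\Lambda$ of $\G$ such that $f^n\Phi = \Phi\Lambda$. The eigenvalues of $\Lambda$ on the Lie algebra satisfy $|\alpha| > 1 > |\beta|$.
\end{theorem}

Rescale $\psi^u_x$ and $\psi^s_x$ so that the leafwise measures equal $\Leb_V$. We call these parametrizations {\sl flat}. They are unique up to multiplication of the variable by an element of $V$ of modulus one. If $d := \dim_\R V$, then $f$ multiplies the unstable parameter by a number of modulus $\la^{1/d}$, and the stable parameter by one of modulus $\la^{-1/d}$.

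The first lemma adapts a method of Sibony \cite{Si}.

\begin{lemma} \label{lem:derivative}
For every box $P$ there are an open set $W'$ with $\mu(P \cap W') > 0$ and a constant $K$ such that every flat parametrization $\psi$, stable or unstable, satisfies $|\psi'(\zeta)| \le K$ whenever $\psi(\zeta) \in W'$.
\end{lemma}

\begin{proof}
Let $v$ be a continuous potential of $T_P^+ + T_P^-$ on $U$. A potential of $T_P^\pm$ is harmonic along the leaves of that current and pluriharmonic off their union. Hence $(dd^cv)^2 = 2\mu|_P$. By (a), an unstable $\psi$ that meets a leaf $D^u_b$ runs inside it, so $\psi^*T_P^- = 0$. The stable case is symmetric. In both cases $\psi^*dd^cv \le \Leb_V$ on $\psi^{-1}(U)$.

Take a coordinate ball $\{|z|<1\} \Subset U$ charged by $\mu|_P$. Let $\hat v$ be the continuous plurisubharmonic function on the closed ball with $(dd^c\hat v)^2 = 0$ and with the boundary values of $v$. By the domination principle, $\mu|_P$ charges $\{\hat v > v\}$; see \cite{BT} for both facts. Define
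\[
\rho := \max\{0, \ \hat v + \ve(|z|^2 - 2) - v\}
\]
on the ball, and extend it by zero. For small $\ve>0$, the set $W := \{\rho > 0\}$ is relatively compact in the ball and is charged by $\mu|_P$. The function $\rho + v$ is plurisubharmonic on $U$, and $dd^c(\rho+v) \ge \ve \, dd^c|z|^2$ on $W$.

Choose $W' \Subset W$ charged by $\mu|_P$, and a cutoff $\chi$ supported in $W$ and equal to $1$ near $\ol{W'}$. For $y \in W'$ put $u_y := \chi\log|z-y| + M\rho$. If $M$ is large, independently of $y$, then $u_y + Mv$ is plurisubharmonic on $U$. Suppose $\psi(\zeta_0) = y$, and let $q$ be the logarithmic potential of the restriction of $\Leb_V$ to $\{|\zeta-\zeta_0|<2\}$. On that disc $q$ is bounded independently of $\zeta_0$, and
\[
u_y \circ \psi + Mq - \log|\zeta-\zeta_0|
\]
is subharmonic. The maximum principle on $\{|\zeta-\zeta_0| \le 1\}$ bounds $\log|\psi'(\zeta_0)|$ from above.
\end{proof}

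Next we control the angle between stable and unstable manifolds. For typical $x$, put $N(x) := |(\psi^u_x)'(0) \wedge (\psi^s_x)'(0)| > 0$.

\begin{lemma} \label{lem:angle}
For typical $x$ there is a holomorphic section of $(\psi^u_x)^*\bigwedge^2TX$ whose norm $N^u_x$ satisfies $N^u_x(\zeta) = N(\psi^u_x(\zeta))$ whenever $\psi^u_x(\zeta)$ is typical. If $N^u_x(\zeta) \neq 0$, then all $g^n$ $(n \ge 0)$ are local isomorphisms at $\psi^u_x(\zeta)$. There is a function $N^s_x$ with the symmetric properties.
\end{lemma}

\begin{proof}
We have $N \circ f = |\Jac f| \, N$. Put $x_n(\zeta) := \psi^u_{g^nx}(\alpha_{-n}(x)\zeta)$ and
\[
N^u_x(\zeta) := \lim_{n \to \infty} N(g^nx) \, |\Jac f^n|(x_n(\zeta)).
\]
By (b), $f^n$ is holomorphic at $x_n(\zeta)$. The distance from $x_n(\zeta)$ to $g^nx$ decays exponentially, while $g^nx$ approaches the critical and indeterminacy sets at most subexponentially. So the ratios of consecutive terms tend to one exponentially fast, locally uniformly in $\zeta$. Each term is the norm of a holomorphic section, up to a factor tending to one. Hence the limit is such a norm. Where it is nonzero, none of the Jacobians vanishes.

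Suppose that $x' = \psi^u_x(\zeta)$ is typical. Fix a compact set of measure greater than $1/2$ on which $N$ is continuous and positive. By Birkhoff's theorem, $g^nx$ and $g^nx'$ lie in it simultaneously for infinitely many $n$. Along these times $N(g^nx)/N(g^nx') \to 1$. Since $N(x') = N(g^nx')\,|\Jac f^n|(g^nx')$, we get $N^u_x(\zeta) = N(x')$.
\end{proof}

A {\sl sub-box} is obtained by restricting $\nu^\pm$ to compact sets of positive measure and passing to their supports.

\begin{lemma} \label{lem:isometry}
Every box has a sub-box whose horizontal leaves lie in typical unstable manifolds, and whose holonomies between these leaves have the form $\zeta \mapsto \epsilon\zeta + t$ in flat coordinates, with $\epsilon, t \in V$ and $|\epsilon|=1$.
\end{lemma}

\begin{proof}
{\it Step 1: stable graphs.} Choose a compact set of typical points of $P \cap W'$, of positive measure, on which $\psi^u_x$ and $N^u_x$ depend continuously on $x$. Fix $a_0$ such that the set $B'$ of all $b$ with $[a_0,b]$ in this compact set has positive measure. Fix $b_0$ in the support of $\nu^-|_{B'}$. Put $\Psi_b := \psi^u_{[a_0,b]}$, and take local coordinates $(z,w)$ in which $\Psi_{b_0}(\zeta) = (\zeta,0)$. In what follows $r>0$ is small and $b \in B'$ is close to $b_0$.

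Let $\psi$ be the flat stable parametrization at a typical point $\Psi_b(t)$ with $|t|<r$. By Lemma \ref{lem:derivative}, $\psi'$ is uniformly bounded on a fixed disc. By Lemma \ref{lem:angle}, $|(w \circ \psi)'(0)|$ is uniformly bounded below. So the image of $\psi$ contains a graph $z = \varphi(w)$ through this point, over a fixed disc $|w|<r_1$ and with uniformly bounded slope. We call these graphs {\sl admissible}. We use the same word for the parts over $|w|<r_1$ of the leaves $D^s_a$ through points $(t,0)$ with $|t|<r$.

Fix $R>1$ so large that every holomorphic function on $|s|<R$ that omits $0$ and $1$, and whose value at $0$ lies in $[1/3,1/2]$, has positive real part at $s=1$. This is possible by Montel's theorem. Consider the discs
\[
(1-s)\Psi_{b_0}(\zeta) + s\Psi_b(\zeta), \qquad |\zeta|<2r,
\]
indexed by $|s|<R$. If $b$ is close to $b_0$, Rouch\'e's theorem shows that an admissible graph meets each of them transversally at a single parameter $\zeta = \xi(s)$. The function $\xi$ is holomorphic, and $\xi(1) - \xi(0) \to 0$ uniformly as $b \to b_0$.

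{\it Step 2: holonomy almost everywhere.} For almost every $t \in V$ with $|t|<r$, the point $x_t := \Psi_{b_0}(t)$ is typical. Let $\xi_t$ correspond to its graph, and put $h(t) := \xi_t(1)$. By (a) and (b), the map $h$ is injective and $\Psi_b(h(t))$ is regular.

By recurrence there is $n$ such that $f^nx_t \in P$ and $f^n\Psi_b(h(t))$ lies on the stable leaf of $P$ through $f^nx_t$. Thus $h$ agrees at $t$ with a local holonomy of $P$ between the curves $f^n\Psi_{b_0}$ and $f^n\Psi_b$. Countably many such local holonomies suffice for all $t$. On the set where $h$ agrees with one of them, $h$ has a complex derivative by Lemma \ref{lem:holonomy}. On both curves, $\Leb_V$ is the pull-back of $\la^{-n}T^+$. It dominates the pull-back of $\la^{-n}T_P^+$, and on the first curve the two agree over $P$ by Lemma \ref{lem:leafwise}. Since $h$ is injective, we can sum over the pieces and obtain
\begin{equation} \label{eqn:length}
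h_*\bigl(\Leb_V|_{\{|t|<r\}}\bigr) \le \Leb_V.
\end{equation}
The same holds for the holonomy from $\Psi_b$ to $\Psi_{b_0}$ along the graphs through typical points of $\Psi_b$.

{\it Step 3: the case $V = \C$.} Almost every point of a typical stable manifold is now typical. So Lemma \ref{lem:derivative} bounds $N^s_{x_t}$ from above on a fixed disc, while $N^s_{x_t}(0)$ is bounded below. Hence $N^s_{x_t}$ has no zero on a smaller fixed disc. After decreasing $r_1$, Lemma \ref{lem:angle} and (a) show that distinct admissible graphs are disjoint. Therefore $\xi_t(s)$ is a holomorphic motion of a dense subset of $\{|t|<r\}$. By the $\la$-lemma \cite{MSS}, $h$ extends to a quasiconformal embedding of this disc. By Step 2 its differential is complex linear almost everywhere, so $h$ is holomorphic. By Lemma \ref{lem:leafwise}, it preserves area on the set $\{t \mid x_t \in P\}$, which has positive area. Hence $|h'| \equiv 1$, and $h$ is an isometry.

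{\it Step 4: the case $V = \R$.} Here admissible graphs may cross. However, by (a), none of them crosses a leaf of $P$. Identify the leaves of $P$ that meet $\{|z|<r/2, \ w=0\}$ with a set $A_0$ of parameters. By Lemma \ref{lem:leafwise}, $A_0$ is real and has positive length, and $h(a) := \xi_a(1)$ is real for $a \in A_0$. By the density theorem there are $\delta>0$ and a compact set $A_1 \subset A_0$ of positive length with the following property: for $a \in A_1$ and $0<|\tau|<\delta$, the set $A_0$ has a point between $a+2\tau$ and $a+3\tau$. Take $b$ so close to $b_0$ that $|\xi(1)-\xi(0)|<\delta/2$ for all admissible graphs.

Let $a \in A_1$, and let $\xi$ correspond to an admissible graph with $\xi(0)$ and $\xi(1)$ real and $\tau := \xi(0) - a \neq 0$. We claim that $\xi(1) - h(a)$ has the sign of $\tau$. This is clear if $|\tau| \ge \delta$. Otherwise choose $a' \in A_0$ between $a+2\tau$ and $a+3\tau$. The holomorphic function
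\[
\frac{\xi(s) - \xi_a(s)}{\xi_{a'}(s) - \xi_a(s)}
\]
omits $0$ and $1$, and its value at $0$ lies in $[1/3,1/2]$. Its value at $1$ is real, hence positive by the choice of $R$. So the claim for $\xi$ follows from the claim for $\xi_{a'}$, for which $|\tau|$ has at least doubled. After finitely many steps we reach $|\tau| \ge \delta$, and the claim is proved.

Let $a_1 < a_2$ be in $A_1$. By the claim and (\ref{eqn:length}), $h$ sends almost every point of $[a_1,a_2]$ into $[h(a_1),h(a_2)]$, and $h(a_2) - h(a_1) \ge a_2 - a_1$. The holonomy in the other direction gives the opposite inequality. Thus $h$ is a translation on $A_1$.

In both cases we have found one set of stable leaves, of positive measure, that works for all $b \in B'$ near $b_0$. This gives the sub-box.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:rigid}$]
Apply Lemma \ref{lem:isometry} to $f$, and then to $g$ on the resulting sub-box. We obtain a box in which $A$ and $B$ are compact subsets of $V$ and $\mu|_P$ is Lebesgue measure on $A \times B$. Each map $a \mapsto [a,b]$ extends to a translate of a flat unstable parametrization, and each map $b \mapsto [a,b]$ to a translate of a flat stable one. We may assume that these extensions vary continuously. They define a separately holomorphic map on the cross $(A \times \C) \cup (\C \times B)$.

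The meromorphic cross theorem \cite{Sh,JP} states that a separately meromorphic function on such a cross, with $A$ and $B$ nonpolar and locally regular, extends meromorphically to $\C^2$. Local regularity is achieved by removing polar subsets. Applying the theorem to ratios of homogeneous coordinates, we get a meromorphic map $\Phi : \C^2 \to X$ extending our map. Let $Q$ be the set of $(a,b)$ such that $a$ and $b$ are density points of $A$ and $B$, the point $[a,b]$ is typical, and $\Phi$ is holomorphic at $(a,b)$. It has full measure in $A \times B$, and $\Phi$ is a local isomorphism at each of its points.

Let $\mathcal E$ be the group of maps $(\zeta,\eta) \mapsto (\epsilon\zeta + t, \ \epsilon'\eta + t')$ with coefficients in $V$ and $|\epsilon| = |\epsilon'| = 1$. Put $\Lambda_0 := \mathrm{diag}(\la^{1/d}, \la^{-1/d})$. We claim that if $q, q' \in Q$ and $f^n\Phi(q) = \Phi(q')$, then
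\begin{equation} \label{eqn:return}
f^n\Phi = \Phi\Lambda \quad \mbox{for some } \Lambda \in \mathcal E\Lambda_0^n \mbox{ with } \Lambda(q) = q'.
\end{equation}
Indeed, on the horizontal and vertical lines through $q$, the germ $\Phi^{-1}f^n\Phi$ agrees with some $\Lambda = (\Lambda_1,\Lambda_2) \in \mathcal E\Lambda_0^n$. The set of $\eta \in B$ with $\Lambda_2(\eta) \in B$ has density one at the second coordinate of $q$. For such $\eta$, by (a), the germ sends the horizontal line at height $\eta$ into the one at height $\Lambda_2(\eta)$. So its second component is $\Lambda_2$, by the identity theorem. The first component is treated in the same way, and (\ref{eqn:return}) follows.

By Poincar\'e recurrence, (\ref{eqn:return}) holds for some $n \ge 1$. Move the origin to the fixed point of $\Lambda$ in $V^2$. Then $\Lambda = \mathrm{diag}(\alpha,\beta)$ with $|\alpha| = |\beta|^{-1} = \la^{n/d}$. The group $\Gamma := \{\gamma \in \mathcal E \mid \Phi\gamma = \Phi\}$ is normalized by $\Lambda$, because $f$ is birational. Its translation subgroup $\Gamma_0$ is discrete, and $\Lambda\Gamma_0 = \Gamma_0$. Hence the real span of $\Gamma_0$ splits as $W = W_1 \oplus W_2 \subset V \oplus V$. As $\Lambda$ preserves a lattice in $W$, we have $\dim W_1 = \dim W_2$. For $\gamma \in \Gamma$, the commutator of $\Lambda$ and $\gamma$ is the translation by $(\Lambda - 1)\gamma(0)$, so $\gamma(0) \in W$. The linear part of $\gamma$ preserves $\Gamma_0$. Thus $\Gamma$ preserves $W$, and hence the distance to $W$.

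For almost every $q \in Q$, there are infinitely many $k>0$ with $f^{nk}\Phi(q) \in \Phi(Q)$. For these $k$, (\ref{eqn:return}) shows that $\Lambda^kq \in \Gamma Q$. So $\dist(\Lambda^kq, W)$ stays bounded along them, which forces the first coordinate of $q$ to lie in $W_1$. Therefore $W_1 = V$, and $\Gamma_0$ is a lattice in $V^2$. The maps $\Phi$ and $\Lambda$ descend to $\G := \C^2/\Gamma_0$.

If $V = \C$, then $\G$ is a compact torus dominating a projective surface. So it is Abelian and $\Phi$ is rational.

If $V = \R$, then $\G \cong (\C^*)^2$, and it remains to prove that $\Phi$ is rational. Average $\Phi^*\om$ over $\R^2/\Gamma_0$. The result is a positive closed current whose coefficients depend only on $y := \mathrm{Im}(\zeta,\eta)$. The real part of its matrix is therefore the Hessian of a convex function $\varphi(y)$, which we normalize by $\varphi \ge 0 = \varphi(0)$. Pull-back by $\Phi$ is continuous on positive closed $(1,1)$-currents, and $\Phi\Lambda^k = f^{nk}\Phi$. Hence the Laplacian of $\varphi \circ \Lambda^k$ has mass $O(\la^{n|k|})$ on $\{|y| \le 2\}$, for $k \in \Z$. A nonnegative convex function vanishing at $0$ is bounded on $\{|y| \le 1\}$ by a constant times this mass. Since $|\alpha| = |\beta|^{-1} = \la^n$, the function $\varphi$ grows at most linearly along both axes. By convexity its gradient is bounded on $\R^2$.

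In the coordinates given by a basis of $\Gamma_0$, the measure $\partial^2\varphi/\partial y_1^2$ thus has finite mass on every strip $\{|y_2| \le K\}$. This means that $\Phi$ has finite area on almost every line $\C^* \times \{w\}$, so it is rational on such a line. The same holds in the other direction. By Hurwitz's theorem on separately rational functions, $\Phi$ is rational.
\end{proof}

\section{Mirrors} \label{sec:mirror}

We now combine the preceding sections and prove the results of Section \ref{sec:main}. Put $F := f \times g$. If $C$ is wandering, then $F$ is a local isomorphism at a general point of $\Delta_n$ and sends $\Delta_n$ to $\Delta_{n+1}$.

\begin{proposition} \label{prop:nondense}
If a wandering curve $C$ contains infinitely many periodic points, then $\bigcup_n\Delta_n$ is not Zariski dense in $X \times X$.
\end{proposition}

\begin{proof}
Suppose that it is dense. This assumption and the hypothesis are unaffected by a change of AS model (Lemma \ref{lem:regular}), by a change of the complex embedding of $\K$, or by replacing $C$ with $C_j$. By Proposition \ref{prop:independent} and Theorems \ref{thm:flat} and \ref{thm:rigid}, we may assume that $f^n\Phi = \Phi\Lambda$ as in Theorem \ref{thm:rigid}. We may also assume that $C$ meets a Zariski open set over which $\Phi$ is a finite \'etale cover.

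Let $x \in C$ be a regular periodic point in this open set. The preimages of $x$ at which $\Phi$ is a local isomorphism form a finite set, stable under a power of $\Lambda$. So they are periodic under $\Lambda$, hence torsion. By Theorem \ref{thm:MM}, some curve $C'$ over $C$ is a torsion translate of a connected one-dimensional subgroup $H$. Choose $N \ge 1$ with $NC' \subset H$, in additive notation.

The determinant of $\Lambda$ is a root of unity. This is clear for $(\C^*)^2$. For an Abelian surface it follows from the finiteness of the canonical representation \cite[Theorem 14.10]{Ue}. Replacing $n$ by a multiple, we may assume $\det\Lambda = 1$. Then the endomorphism $\Lambda^k + \Lambda^{-k}$ is scalar on the Lie algebra, so it preserves $H$. Consequently all points $(\Lambda^kz, \Lambda^{-k}z)$ with $z \in C'$ and $k \in \Z$ lie in the three-dimensional subgroup
\[
\{\, (z_1,z_2) \in \G \times \G \mid N(z_1+z_2) \in H \,\}.
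\]
Hence $\bigcup_k\Delta_{nk}$ is not dense. Applying $F, \dots, F^{n-1}$, we reach a contradiction.
\end{proof}

\begin{lemma} \label{lem:closure}
If $C$ is wandering and $\bigcup_n\Delta_n$ is not Zariski dense, then $C$ is a mirror.
\end{lemma}

\begin{proof}
Let $Z$ be the Zariski closure. Each irreducible component of $Z$ is the closure of the curves $\Delta_n$ that it contains, so $F$ permutes the components birationally. If the singular locus of $Z$ contained one $\Delta_n$, it would contain all of them, which is impossible. So $\Delta_0$ lies in a unique component $Y$, and $Y$ is smooth at a general point of $\Delta_0$. This component is invariant under some $F^n$. It is also invariant under the exchange $\si$ of the factors, which fixes $\Delta_0$ pointwise and satisfies $\si F\si = F^{-1}$. Both projections of $Y$ contain all the curves $C_{nk}$, so both are surjective.

Suppose $\dim Y = 3$. The general fiber $Y_x$ of the first projection is then a curve in $X$ of a fixed degree $e>0$. As the second projection is surjective, no component of a general $Y_x$ lies in any prescribed curve. For a large multiple $k$ of $n$ we have $g^{\pm k}(Y_x) = Y_{f^{\pm k}x}$, and Lemma \ref{lem:big} gives $2e \ge 3e$. Hence $\dim Y = 2$. A resolution of $Y$, with the first projection, $\wt f := F^n$, $\si$ and $D := \Delta_0$, satisfies Definition \ref{def:mirror}.
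\end{proof}

For polynomial automorphisms the next lemma is \cite[Proposition 7.1]{DuF}.

\begin{lemma} \label{lem:converse}
A mirror contains infinitely many periodic points.
\end{lemma}

\begin{proof}
In the notation of Definition \ref{def:mirror}, we have $\la(\wt f) = \la^n > 1$. The curve $D$ is wandering, since $\wt f^k(D)$ lies over $C_{nk}$. The map $\pi$ is unramified at a general point of $D$, for otherwise it would ramify along every $\wt f^k(D)$. So it suffices to find infinitely many periodic points of $\wt f$ on $D$. By Lemmas \ref{lem:regular} and \ref{lem:energy}, we may change the model and the complex embedding. We thus assume that $(Y,\wt f,D) = (X,f,C)$ and that (\ref{eqn:normal}) and (\ref{eqn:BD}) hold.

Fix a box $P$. The convergence (\ref{eqn:cross}) uses only Proposition \ref{prop:converge}, and it shows that $\tau^\pm_{k,P} \neq 0$ for large $k$. So there are uncountably many smooth points $c \in C$ such that $C_k$ crosses the stable leaf of a typical point of $P$ transversally at $f^k(c)$. There are also points $c' \in C$ with the symmetric property for $g$. We may take $c$ and $c'$ regular, with $\si$ a local isomorphism at both.

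Take arbitrarily small discs in $C$ around $c$ and $c'$. By recurrence and the inclination lemma, a forward iterate of the first contains a graph close to a horizontal leaf of $P$. Likewise, a backward iterate of the second contains a graph close to a vertical leaf. The iterates are local isomorphisms on the parts concerned, and the two graphs meet. Hence there are $x \in C$ near $c$ and $N \ge 1$ such that $f^N$ is a local isomorphism at $x$, and $x' := f^N(x)$ lies on $C$ near $c'$. Then $f^N = \si f^{-N}\si$ is a local isomorphism at $x'$ and sends it to $x$. So $x$ is periodic. The closure of the set of periodic points of $C$ thus contains every choice of $c$, and the set is infinite.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Periodic curves obviously contain infinitely many periodic points, and mirrors do so by Lemma \ref{lem:converse}. Conversely, let $C$ contain infinitely many periodic points. By Lemma \ref{lem:regular} it contains a regular one, so no iterate contracts it. Thus $C$ is invariant or wandering. In the first case, an iterate of $f$ induces an automorphism of $\wt C$ with infinitely many periodic points. Such an automorphism of a compact Riemann surface has finite order, so $C$ is a periodic curve. In the second case, $C$ is a mirror by Proposition \ref{prop:nondense} and Lemma \ref{lem:closure}.
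\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main2}$]
Blow up a compactification of $S$ to make $f$ AS. The closure of $C$ is wandering, so the sufficiency follows from Theorem \ref{thm:main}. For the necessity, take $Y$, $\wt f$, $\si$ as in Definition \ref{def:mirror}, and let $S'$ be the normalization of $S$ in $\C(Y)$. Then $\wt f$ is an automorphism of $S'$. By purity, the branch locus of $S' \to S$ is a union of curves. These are invariant, so there are none. As $S$ is simply connected, $S' = S$, and $\si$ is a birational involution of $S$ with $\si f^n = f^{-n}\si$.

If $S$ is projective, the curves contracted by $\si$ are permuted by $f^n$. So there are none, and $\si = \si^{-1}$ is an automorphism. If $S$ is affine, the set where $\si$ fails to be a morphism into $S$ is the polar locus of its coordinate functions. It is a union of invariant curves, hence empty.
\end{proof}

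\begin{proof}[Proof of Theorem $\ref{thm:main3}$]
By Theorem \ref{thm:main} it suffices to exclude mirrors. If there were one, the rational function $\varphi := \pi^*\Omega/\si^*\pi^*\Omega$ on $Y$ would satisfy $\varphi \circ \wt f = \delta^{2n}\varphi$. It would be nonconstant, so $\wt f$ would preserve a fibration. This forces $\la(\wt f) = 1$ \cite{DF}, whereas $\la(\wt f) = \la^n$.
\end{proof}

\section{An Example} \label{sec:example}

Consider the affine cubic surface
\[
S_\theta : \quad z_1z_2z_3 + z_1^2 + z_2^2 + z_3^2 - \theta_1z_1 - \theta_2z_2 - \theta_3z_3 + \theta_4 = 0.
\]
For $\{i,j,k\} = \{1,2,3\}$, let $\si_i$ be the involution that replaces $z_i$ by $\theta_i - z_i - z_jz_k$. Through the Riemann--Hilbert correspondence, the words of even length in the $\si_i$ describe the nonlinear monodromy of the sixth Painlev\'e equation. Let $f$ be a cyclically reduced word in which all three involutions occur. Then $\la(f)>1$, and $f$ has no invariant curve in $S_\theta$ \cite{IU1,CL}.

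Assume first that $S_\theta$ is smooth and that $\theta_1^2$, $\theta_2^2$, $\theta_3^2$ are distinct. Then $S_\theta$ is the complement of a triangle of lines in a smooth projective cubic. Each side is met by a line of the cubic that misses the other two sides, so a small loop around it is contractible in $S_\theta$. Hence $S_\theta$ is simply connected. The surface has no nontrivial affine symmetry. By a theorem of \`El'-Huti \cite{El}, its automorphism group is therefore the free product $\langle\si_1\rangle * \langle\si_2\rangle * \langle\si_3\rangle$.

In this group, $f^n$ can be conjugate to $f^{-n}$ only if the word $f$ read backwards is a cyclic permutation of $f$. Conversely, in that case the periodic word $\cdots fff \cdots$ is symmetric about one of its letters, so a conjugate of some $\si_i$ reverses $f$. Each $\si_i$ fixes the curve $2z_i + z_jz_k = \theta_i$. Theorem \ref{thm:main2} now gives a complete answer: {\sl some curve in $S_\theta$ contains infinitely many periodic points of $f$ if and only if the word $f$ read backwards is a cyclic permutation of itself.} In particular, the map
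\[
f = (\si_1\si_2\si_3)^2
\]
has only finitely many periodic points on each algebraic curve in $S_\theta$.

The same word is studied in \cite[\S8]{IU2} at the singular parameter $\theta = (8,8,8,28)$. There the exchange of $z_1$ and $z_3$ preserves the surface and conjugates $f$ to $f^{-1}$. By Theorem \ref{thm:main}, every irreducible component of the plane section $z_1 = z_3$ contains infinitely many of the isolated periodic points counted in that paper.

\end{document}
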